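\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Id}{\mathrm{Id}}

\title{\textbf{The generic KAM theorem without non-degeneracy\\ or arithmetic conditions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the KAM theorem holds for a generic perturbation of a real-analytic integrable Hamiltonian if and only if its frequencies do not satisfy an integer relation identically. The Hamiltonian may be degenerate in the sense of R\"ussmann, and all its frequency vectors may violate the Bruno--R\"ussmann condition. The proof rests on a KAM theorem whose threshold is proportional to the distance to the degenerate Hamiltonians, which is optimal. For smooth integrable Hamiltonians, we prove the generic statement along a sequence of values of the small parameter, and we show that it can fail along another sequence.
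\end{abstract}

\section{Introduction}

We study Hamiltonian systems close to integrable,
\[ H(I,\theta)=h(I)+\epsilon f(I,\theta),\qquad \dot I=-\partial_\theta H,\quad \dot\theta=\partial_I H, \]
where $(I,\theta)\in\R^n\times\T^n$, $\T^n=\R^n/\Z^n$ and $n\geq2$. At $\epsilon=0$ the phase space is foliated by the invariant tori $\{I\}\times\T^n$, which carry linear flows of frequency $\nabla h(I)$. We ask for which $h$, and for which $f$, nearby quasi-periodic tori fill a proportion of the phase space that tends to one as $\epsilon$ tends to zero.

\subsection{Non-degenerate Hamiltonians}

Kolmogorov's theorem \cite{Kol54,Arn63a} has two hypotheses: the Hessian of $h$ is invertible, and the frequency of the torus is Diophantine. The second can be relaxed to the Bruno--R\"ussmann condition \cite{Rus01}; Bounemoura and Fischler \cite{BF14} gave a proof of this by rational approximations. Under the first hypothesis, the tori miss a set of measure $O(\sqrt\epsilon)$ \cite{Nei81,Pos82}.

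For analytic $h$, and if \emph{all} perturbations are allowed, our question has a complete answer. By R\"ussmann \cite{Rus01} it suffices that the image of $\nabla h$ lie in no linear hyperplane, and by Sevryuk \cite{Sev95} this is necessary. Sevryuk's perturbations are very special, however, and they say nothing about a typical $f$.

\subsection{Properly degenerate Hamiltonians}

Arnold \cite{Arn63b} discovered that the perturbation can supply the missing non-degeneracy. In his setting $h$ depends on only some of the actions, and the average of $f$ over the fast angles is integrable, or nearly so. This theory was developed in \cite{Fej04,CP10}, and extended to any number of time scales by Han, Li and Yi \cite{HLY10}. In these works the space spanned by the frequencies is rational. The angles thus split into fast and slow ones, and averaging over the fast angles gains powers of $\epsilon$.

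\subsection{Linear Hamiltonians}

For $h(I)=\omega\cdot I$, Bounemoura \cite{Bou16b} proved that the KAM theorem holds for a generic $f$ when $\omega$ is non-resonant, and fails when $\omega$ is resonant; see also \cite{EFK15,Bou16a} for the neighborhood of a Liouville torus. If $\omega$ is Liouville, averaging only gives
\begin{equation}\label{avg}
h+\epsilon[f]+o(\epsilon),\qquad [f](I)=\int_{\T^n}f(I,\theta)\,d\theta,
\end{equation}
with no rate in the remainder. This is enough because $\nabla^2h=0$: after division by $\epsilon$ the Hessian is bounded, and the classical theorem applies.

These arguments do not cover a general degenerate $h$. A simple example is
\[ h(I)=(I_1+\alpha I_2)^2+I_3^2, \]
with $\alpha$ irrational but not Bruno. Here resonances are dense, no frequency satisfies the Bruno--R\"ussmann condition, and there is no fixed splitting of the angles. The Hessian of $h+\epsilon[f]$ has eigenvalues of order $1$ and of order $\epsilon$. The classical thresholds then require a remainder bounded by a higher power of $\epsilon$, which averaging cannot provide.

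\subsection{Approach via weighted divisors}

We treat an arbitrary analytic $h$, and show that the only obstruction to the generic KAM theorem is an identity $k\cdot\nabla h\equiv0$ with $k\in\Z^n\setminus\{0\}$ (Theorem~\ref{thmG}). The generic condition on $f$ is explicit (Theorem~\ref{thmC}).

The reason is that the remainder in \eqref{avg} is already small enough. The true threshold of the KAM theorem is proportional to the \emph{smallest} scale of the integrable part, and does not depend on the others (Theorem~\ref{thmU}). To see this, we compare each divisor $k\cdot\nabla h(I)$ with its own supremum $a_h(k)$. If $a_h(k)$ is small, the divisor is small but it also varies slowly, so it stays away from zero on complex balls whose radius does not depend on $a_h(k)$. Moreover, $h$ enters a step performed by a Hamiltonian flow only through these divisors. The iteration can therefore be run without any upper bound on $h$.

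The iteration itself follows Arnold \cite{Arn63a}. Distinct Diophantine constants for distinct groups of integer vectors are used in the properly degenerate theory \cite{Arn63b,CP10}, and our weights extend that idea. Measuring sublevel sets relative to the supremum is familiar from the work of Kleinbock and Margulis \cite{KM98}. The frequencies of our tori are Diophantine, and in general they are not frequencies of $h$; we make no claim about a prescribed frequency.

Analyticity of $h$ turns out to be essential. For a smooth $h$ and a generic $f$, the proportion occupied by the tori can oscillate between nearly zero and nearly one as $\epsilon\to0$ (Theorem~\ref{thmS}). The example uses the periodic averages of \cite{BF14}.

\section{Statements}

\subsection{Setting}

We write $|\cdot|$ for the Hermitian norm, $D$ for the open unit ball of $\R^n$, and $\Leb$ for outer Lebesgue measure. For $X\subset\R^n$, let
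\[ X_t=\{I\in\C^n:\operatorname{dist}(I,X)<t\},\qquad \T^n_s=\{\theta\in\C^n/\Z^n:|\operatorname{Im}\theta|<s\}. \]
Holomorphic Hamiltonians and transformations are always real at real points. Fix $0<r,s\leq1$. Let $\cA$ be the Banach space of functions holomorphic on $D_r\times\T^n_s$ and continuous on its closure, with the supremum norm $|\cdot|_{r,s}$. We write $f=\sum_k f_k(I)e^{2\pi ik\cdot\theta}$, so that $f_0=[f]$. By Fej\'er's theorem, trigonometric polynomials in $\theta$ are dense in $\cA$. An \emph{analytic integrable Hamiltonian} is a function $h(I)$ holomorphic near the closure of $D_r$.

A \emph{KAM torus} of $H$ is an invariant Lagrangian graph $\{(U(\theta),\theta)\}\subset D\times\T^n$ of class $C^1$, on which the flow is $C^1$-conjugate to a Diophantine linear flow. Its \emph{slope} is $\sup|DU|$. In our statements on analytic Hamiltonians, the tori and conjugacies that we construct are analytic. Let $\cK_\rho(H)$ be the union of the KAM tori of slope at most $\rho$, and
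\[ \cL_\rho(H)=\Leb\big((D\times\T^n)\setminus\cK_\rho(H)\big). \]
We call $f\in\cA$ a \emph{KAM direction} at $h$ if, for every $\rho>0$,
\[ \cL_\rho(h+\epsilon f')\longrightarrow0\qquad\text{as }\epsilon\to0^+\text{ and }f'\to f\text{ in }\cA. \]

\subsection{Non-resonance condition}

For an analytic integrable Hamiltonian $h$, let
\[ N=\{e\in\R^n: e\cdot\nabla h\equiv0\}. \]
R\"ussmann's condition is $N=\{0\}$. We call $h$ \emph{non-resonant} if $N\cap\Z^n=\{0\}$, and \emph{resonant} otherwise. By analyticity, $h$ is non-resonant exactly when at least one of its tori carries a dense orbit. We consider two conditions on $f\in\cA$.
\begin{itemize}
\item[(A)] $f_k\equiv0$ for every non-zero $k\in N\cap\Z^n$.
\item[(B)] If $e\in N$, $e'\in\R^n$ and $e\cdot\nabla[f]\equiv e'\cdot\nabla h$, then $e=0$.
\end{itemize}
Condition (A) is empty when $h$ is non-resonant. Both are empty under R\"ussmann's condition.

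\subsection{Generic KAM theorem}

\begin{theorem}\label{thmG}
Let $h$ be an analytic integrable Hamiltonian. If $h$ is non-resonant, the KAM directions at $h$ contain an open and dense subset of $\cA$. If $h$ is resonant, they lie in a closed subspace of infinite codimension.
\end{theorem}

This follows from a more precise statement. Its last part shows that (B) is the weakest possible condition on the average.

\begin{theorem}\label{thmC}
Let $h$ be any analytic integrable Hamiltonian.
\begin{itemize}
\item[(i)] Every $f\in\cA$ satisfying (A) and (B) is a KAM direction.
\item[(ii)] Every KAM direction satisfies (A).
\item[(iii)] If an analytic integrable Hamiltonian $g$ violates (B), there are $f^\epsilon\in\cA$, converging to $g$ as $\epsilon\to0$, such that $h+\epsilon f^\epsilon$ has no KAM torus for any small $\epsilon>0$.
\end{itemize}
\end{theorem}

\subsection{KAM theorem with a linear threshold}

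For an analytic integrable Hamiltonian $h$ and $e\in\R^n$, set
\[ a_h(e)=\sup_{D_r}|e\cdot\nabla h|,\qquad \mu(h)=\min_{|e|=1}a_h(e). \]
R\"ussmann's condition says that $\mu(h)>0$. Given an integer $m\geq1$ and $M\geq1$, we say that $h$ is of \emph{type} $(m,M)$ if
\[ a_h(e)\leq M\max_{|\alpha|\leq m}|\partial^\alpha(e\cdot\nabla h)(I)|,\qquad e\in\R^n,\ I\in D. \]
This is not a non-degeneracy condition. Every $h$ has a type, and all the elements of a finite-dimensional space have a common type (Lemma~\ref{type}).

\begin{theorem}\label{thmU}
Let $h$ be of type $(m,M)$.
\begin{itemize}
\item[(i)] There is $C$, depending only on $n,r,s,m,M$, such that if $\mu(h)>0$, then for all $P\in\cA$,
\[ \cL_1(h+P)\leq C\left(\frac{|P|_{r,s}}{\mu(h)}\right)^{\frac1{m(m+1)}}. \]
For some $\ell=\ell(n,m)$, the same holds for $P\in C^\ell(\bar D\times\T^n)$, with the $C^\ell$ norm.
\item[(ii)] For every $\mu'>\mu(h)$ there is $P\in\cA$ with $|P|_{r,s}<2\mu'$ such that $h+P$ has no KAM torus.
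\end{itemize}
\end{theorem}

Thus the distance from $h$ to the Hamiltonians without KAM tori is comparable to $\mu(h)$. The theorem applies, with a single constant $C$, to all the multi-scale Hamiltonians $\epsilon_0h_0+\dots+\epsilon_ph_p$ built from given $h_0,\dots,h_p$. No relation between the $\epsilon_i$, and no structure of the $h_i$, is required. For $m=1$, which includes all quadratic $h$, the bound is $C\sqrt{|P|_{r,s}/\mu(h)}$, the size of the resonant zone of a pendulum with twist $\mu(h)$. We have not tried to optimize the exponent for $m>1$.

Theorems~\ref{thmC} and~\ref{thmU} will be deduced from the following local statement.

\begin{proposition}\label{local}
There are $c,C>0$, depending only on $n,r,s,m,M$, and $\ell=\ell(n,m)$, with the following property. Let $h$ be of type $(m,M)$ with $\mu(h)>0$, let $0<t\leq r/2$, and let $X\subset\{I\in\R^n:|I|\leq1-t\}$ be compact. Let $P$ be either holomorphic on $X_t\times\T^n_s$ or of class $C^\ell$ on $\bar D\times\T^n$, and assume that the corresponding norm (supremum or $C^\ell$) is at most
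\[ c\,\mu(h)\,t^{m+1}. \]
Then $X_t\times\T^n$ contains a compact union of KAM tori of $h+P$, of slope at most $t$, whose measure is at least $\Leb(X)-Ct^{1/m}$.
\end{proposition}

\subsection{Smooth integrable Hamiltonians}

Under Kolmogorov's condition, both the type and analyticity can be dropped, at the cost of an arbitrarily small power.

\begin{theorem}\label{thmT}
Let $0<\delta\leq1$ and $L>0$. There are $\ell$ and $\beta>0$, depending on $n,\delta$, and $C$, depending on $n,\delta,L$, with the following property. Let $X\subset D$ and $0<\kappa\leq1$, and assume that
\[ \|h\|_{C^\ell(\bar D)}\leq L,\qquad \|\nabla^2h(I)^{-1}\|\leq\kappa^{-1}\ \text{ for }I\in X,\qquad \|P\|_{C^\ell(\bar D\times\T^n)}\leq\kappa^{1+\delta}. \]
Then $\Leb\big((X\times\T^n)\setminus\cK_\rho(h+P)\big)\leq C\kappa^\beta$, where $\rho=\kappa^{\delta/4}$.
\end{theorem}

The exponent $1+\delta$ cannot be taken below $1$: apply Theorem~\ref{thmU}(ii) to the Hamiltonian $I_1^2+\dots+I_{n-1}^2+\kappa I_n^2$. For comparison, the explicit threshold of \cite{BC18} is of order $\kappa^8$ for this example.

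\begin{theorem}\label{thmS}
Call $h\in C^\infty(\R^n)$ non-resonant if, for almost every $I\in D$, we have $k\cdot\nabla h(I)\neq0$ for all $k\in\Z^n\setminus\{0\}$.
\begin{itemize}
\item[(i)] If $h$ is non-resonant, then $\liminf_{\epsilon\to0^+}\cL_1(h+\epsilon f)=0$ for $f$ in a residual subset of $\cA$.
\item[(ii)] For $n=2$ and every $\eta>0$ there is a non-resonant $h\in C^\infty(\R^2)$ such that, for $f$ in a residual subset of $\cA$, $\liminf_{\epsilon\to0^+}\Leb\cK_1(h+\epsilon f)\leq\eta$.
\end{itemize}
\end{theorem}

\section{Proof of Theorems~\ref{thmG}--\ref{thmU} assuming Proposition~\ref{local}}

We use the bracket $\{F,\chi\}=\partial_\theta F\cdot\partial_I\chi-\partial_IF\cdot\partial_\theta\chi$, which is the derivative of $F$ along the flow of $\chi$.

\begin{proof}[Proof of Theorem~\ref{thmU}]
For (i), define $t$ by $|P|_{r,s}=c\mu(h)t^{m+1}$; if $P=0$, let $t>0$ be arbitrarily small. If $t>r/2$ the estimate is trivial, provided $C$ is large. Otherwise apply Proposition~\ref{local} with $X=\{|I|\leq1-t\}$. The $C^\ell$ case is identical.

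For (ii) we use Sevryuk's mechanism \cite{Sev95}. Since $a_h$ is continuous, there is $k\in\Z^n\setminus\{0\}$ such that $e=k/|k|$ satisfies $a_h(e)<\mu'$. The projection $I\mapsto I-(e\cdot I)e$ maps the convex set $D_r$ into itself, and $|e\cdot I|\leq2$ on $D_r$. Hence $\tilde h(I)=h(I-(e\cdot I)e)$ satisfies $|\tilde h-h|\leq2a_h(e)$ and $k\cdot\nabla\tilde h\equiv0$. Take
\[ h+P=\tilde h+\nu\sin(2\pi k\cdot\theta) \]
with $\nu>0$ small. Along every orbit, $k\cdot\theta$ is constant, and therefore so is $\dot I=-2\pi\nu k\cos(2\pi k\cdot\theta)$. Every graph contains a point where $\dot I\neq0$, and the orbit of this point leaves $D\times\T^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
(i) Let $g=[f]$. In this part, $a_h$, $\mu$ and the type are defined with $r/2$ in place of $r$. By Lemma~\ref{type}, the Hamiltonians $h+\epsilon g$, $\epsilon\in\R$, have a common type $(m,M)$. By (B) and Lemma~\ref{pencil}, applied to $e\mapsto e\cdot\nabla h$ and $e\mapsto e\cdot\nabla g$, there is $c_1>0$ such that
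\begin{equation}\label{mueps}
\mu(h+\epsilon g)\geq c_1\epsilon,\qquad 0<\epsilon\leq c_1.
\end{equation}
Below, $C$ denotes constants independent of $t$, $\epsilon$ and $f'$. Given $0<t\leq r/8$, put $K=(\ln t)^2$ and
\[ X=\big\{|I|\leq1-2t:\ |k\cdot\nabla h(I)|\geq9r^{-1}t\,a_h(k)\ \text{ for }0<|k|\leq K\big\}. \]
The condition is empty for $k\in N$. For $k\notin N$ we apply Lemma~\ref{sub} to $k\cdot\nabla h/a_h(k)$, and get
\[ \Leb(D\setminus X)\leq CK^nt^{1/m}. \]
By Cauchy's estimate, the gradient of $k\cdot\nabla h$ is bounded by $4r^{-1}a_h(k)$ on $D_{r/4}$. So on $X_{2t}$ we have $|k\cdot\nabla h|\geq t\,a_h(k)>0$ whenever $|k|\leq K$ and $k\notin N$. Summing over these $k$, define
\[ Q=\sum f_ke^{2\pi ik\cdot\theta},\qquad \chi=\sum\frac{f_k}{2\pi i\,k\cdot\nabla h}\,e^{2\pi ik\cdot\theta}. \]
Then $\chi$ is holomorphic and bounded on $X_{2t}\times\T^n_s$, it does not depend on $\epsilon$, and $\{h,\chi\}=-Q$. By (A), the function $f-g-Q$ only contains modes with $|k|>K$, so it is bounded by $Ce^{-\pi Ks/2}$ on $D_r\times\T^n_{s/2}$.

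For small $\epsilon$, the time-$\epsilon$ map $\Psi_\epsilon$ of $\chi$ is defined on $X_t\times\T^n_{s/2}$, and it tends to the identity in the $C^1$ norm. We have $h\circ\Psi_\epsilon=h-\int_0^\epsilon Q\circ\Psi_u\,du$. Hence, if $|f'-f|_{r,s}\leq1$, then on this domain
\[ (h+\epsilon f')\circ\Psi_\epsilon=h+\epsilon g+P,\qquad |P|\leq\epsilon\big(Ce^{-\pi Ks/2}+|f'-f|_{r,s}+C_t\,\epsilon\big), \]
where $C_t$ may depend on $t$.

Now $e^{-\pi Ks/2}=o(t^{m+1})$ as $t\to0$. In view of \eqref{mueps}, if we first fix $t$ small and then take $(\epsilon,f')$ close to $(0,f)$, Proposition~\ref{local} applies to $h+\epsilon g$ and $P$, with widths $r/2$ and $s/2$. For small $\epsilon$, the map $\Psi_\epsilon$ sends the resulting tori to KAM tori of $h+\epsilon f'$, of slope at most $2t$, in $D\times\T^n$. It preserves measure, so for $2t\leq\rho$,
\[ \limsup_{(\epsilon,f')\to(0,f)}\cL_\rho(h+\epsilon f')\leq C(\ln t)^{2n}t^{1/m}. \]
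Letting $t\to0$ proves (i).

\medskip

(ii) Let $f$ be a KAM direction, let $k\in N\cap\Z^n$ be non-zero, and let $\phi=\xi(I)e^{-2\pi ik\cdot\theta}$ with $\xi\in C^\infty_c(D)$. Then $\{\phi,h\}=0$. Let $Z$ be the set of points whose full orbit under $h+\epsilon f$ stays in $\bar D\times\T^n$ and has actions in a set of diameter at most $\sqrt n\rho$. This set is compact and invariant, and it contains $\cK_\rho(h+\epsilon f)$.

On $Z$, let $F$ be the infimum of $k\cdot I$ along the orbit. It is measurable and invariant, and $|F-k\cdot I|\leq\sqrt n|k|\rho$. Since the flow preserves measure,
\[ 0=\int_ZF\,\{\phi,h+\epsilon f\}=\epsilon\int_ZF\,\{\phi,f\}. \]
Divide by $\epsilon$, let $\epsilon\to0$, and then let $\rho\to0$. After an integration by parts we obtain
\[ 0=\int_{D\times\T^n}(k\cdot I)\{\phi,f\}=\int_{D\times\T^n}\phi\,k\cdot\partial_\theta f=2\pi i|k|^2\int_D\xi f_k. \]
As $\xi$ is arbitrary, $f_k\equiv0$.

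\medskip

(iii) Let $e\in N\setminus\{0\}$ and $e'\in\R^n$ satisfy $e\cdot\nabla g\equiv e'\cdot\nabla h$. Then
\[ (e-\epsilon e')\cdot\nabla(h+\epsilon g)=-\epsilon^2e'\cdot\nabla g, \]
so $\mu(h+\epsilon g)=O(\epsilon^2)$. Theorem~\ref{thmU}(ii) gives $P_\epsilon=O(\epsilon^2)$ in $\cA$ such that $h+\epsilon g+P_\epsilon$ has no KAM torus. Take $f^\epsilon=g+P_\epsilon/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmG}]
The resonant case follows from Theorem~\ref{thmC}(ii). In the non-resonant case it suffices to show that (B) is an open and dense condition. Let $E$ be the span of the partial derivatives of $h$. Condition (B) says that the linear map
\[ L_f:N\to C^0(\bar D)/E,\qquad e\mapsto e\cdot\nabla[f], \]
is injective, and this is open in $f$. The polynomials in $E$ have bounded degree, so $L_{g_0}$ is injective for $g_0=I_1^p+\dots+I_n^p$ and $p$ large. Composing with a left inverse of $L_{g_0}$, we see that for any $f$, the map $L_{f+\lambda g_0}=L_f+\lambda L_{g_0}$ is injective for all but at most $n$ values of $\lambda$. This gives density.
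\end{proof}

\section{Proof of Proposition~\ref{local}}

In \S\ref{s41} we reduce the proposition, by a scaling, to a statement in which only the weights of the divisors appear. We describe one step of its proof in \S\ref{s42}, iterate in \S\ref{s43}, and treat $C^\ell$ perturbations in \S\ref{s44}.

\subsection{Weighted divisors}\label{s41}

Fix $\tau=m(n+1)$.

\begin{proposition}\label{core}
There are $\varepsilon_*,C>0$, depending only on $n,m,s$, and $\ell=\ell(n,m)$, with the following property. Let $X\subset\R^n$ be compact, let $h$ be holomorphic on $X_1$, and let $b_k$, $k\in\Z^n\setminus\{0\}$, be numbers such that
\begin{equation}\label{weights}
b_k\geq|k|,\qquad \sup_{X_1}|\nabla(k\cdot\nabla h)|\leq b_k.
\end{equation}
Let $P$ be either holomorphic on $X_1\times\T^n_s$ or of class $C^\ell$ on $\R^n\times\T^n$, with corresponding norm at most $\varepsilon\leq\varepsilon_*$. Then there is $G:\R^n\to\R$, with $\|G\|_{C^{m+1}}\leq C\varepsilon$, such that for
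\[ Y=\big\{I\in X:\ |k\cdot\nabla(h+G)(I)|\geq b_k|k|^{-\tau}\ \text{ for all }k\neq0\big\} \]
there is a continuous map $\Phi:Y\times\T^n\to\R^n\times\T^n$ with the following properties.
\begin{itemize}
\item[(a)] For $I\in Y$, the map $\Phi(I,\cdot)$ is a Lagrangian embedding, $C\varepsilon$-close to $\theta\mapsto(I,\theta)$ in the $C^1$ norm. It conjugates the linear flow of frequency $\nabla(h+G)(I)$ to the flow of $h+P$, and it is analytic if $P$ is holomorphic.
\item[(b)] $\Leb\Phi(Y\times\T^n)\geq\Leb Y$.
\end{itemize}
\end{proposition}

Note that the constants depend neither on $X$, nor on $h$, nor on the weights.

\begin{proof}[Proof of Proposition~\ref{local} assuming Proposition~\ref{core}]
Write $\mu=\mu(h)$. In the $C^\ell$ case, first extend $P$ to $\R^n\times\T^n$ by a bounded extension operator. Put $I=tJ$ and
\[ \tilde h(J)+\tilde P(J,\theta)=\frac{h(tJ)+P(tJ,\theta)}{\mu t^2}. \]
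This changes the flow only by a constant rescaling of time. By Cauchy's estimate on $X_t\subset D_{r/2}$, condition \eqref{weights} holds for $\tilde h$ and the set $t^{-1}X$ with
\[ b_k=\frac{2a_h(k)}{r\mu}\geq|k|. \]
The norm of $\tilde P$ is at most $\varepsilon=Cc\,t^{m-1}$, so Proposition~\ref{core} applies when $c$ is small. In the original variables, (a) gives KAM tori of slope at most $Ct\varepsilon\leq t$, lying in $X_t\times\T^n$. Their union is compact, and by (b) its measure is at least $\Leb(tY)$.

It remains to estimate $X\setminus tY$. If $I$ belongs to this set, then for some $k\neq0$,
\[ |\phi_0(I)+\phi_1(I)|<2r^{-1}t|k|^{-\tau},\qquad \phi_0=\frac{k\cdot\nabla h}{a_h(k)},\quad \phi_1(I)=\frac{\mu t}{a_h(k)}\,k\cdot(\nabla G)(I/t). \]
Since $a_h(k)\geq\mu|k|$, we have $\|\phi_1\|_{C^m}\leq Ct^{1-m}\varepsilon\leq Cc$. Thus Lemma~\ref{sub} applies for small $c$, uniformly in $k$, and
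\[ \Leb(X\setminus tY)\leq C\sum_{k\neq0}(t|k|^{-\tau})^{1/m}\leq Ct^{1/m}.\qedhere \]
\end{proof}

\subsection{KAM step}\label{s42}

\begin{proposition}\label{step}
There are $c,C>0$, depending only on $n$, with the following property. Let $0<t\leq\sigma<s/2$, with $s\leq1$. Let $h$ be holomorphic on $X_t$, with $|k\cdot\nabla h|\geq t$ there for $0<|k|\leq K$. Let $P$ be holomorphic on $X_t\times\T^n_s$ with $|P|\leq\varepsilon$, and assume that $\eta=\varepsilon t^{-n-3}\leq c$. Then there is a holomorphic symplectic embedding $\Phi:X_{t/2}\times\T^n_{s-2\sigma}\to X_t\times\T^n_s$ such that $(h+P)\circ\Phi=h+[P]+P^+$ and
\[ |\Phi-\Id|\leq C\eta t\leq t/4,\qquad |D\Phi-\Id|\leq C\eta,\qquad |P^+|\leq C\varepsilon\big(\eta+\sigma^{-n}e^{-\pi K\sigma}\big). \]
\end{proposition}

\begin{proof}
\textit{1. Truncation.} Write $P=[P]+Q+R$, where $Q$ collects the modes with $0<|k|\leq K$. Since $|P_k|\leq\varepsilon e^{-2\pi|k|s}$, on $X_t\times\T^n_{s-\sigma}$ we have
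\[ |R|\leq C\varepsilon\sigma^{-n}e^{-\pi K\sigma},\qquad |Q|\leq2\varepsilon+\sup|R|. \]

\textit{2. Linear equation.} The function
\[ \chi=\sum_{0<|k|\leq K}\frac{P_k}{2\pi i\,k\cdot\nabla h}\,e^{2\pi ik\cdot\theta} \]
solves $\{h,\chi\}=-Q$. On the same domain, $|\chi|\leq C\varepsilon t^{-1}\sigma^{-n}\leq C\eta t^2$.

\textit{3. Change of coordinates.} On $W=X_{3t/4}\times\T^n_{s-\sigma-t/4}$, Cauchy's estimates give $|\nabla\chi|\leq C\eta t$ and $|\nabla^2\chi|\leq C\eta$. If $c$ is small, the flow $\Psi_u$ of $\chi$ therefore maps $X_{t/2}\times\T^n_{s-2\sigma}$ into $W$ for $0\leq u\leq1$. The map $\Phi=\Psi_1$ satisfies the first two estimates, the second by Gronwall's lemma.

\textit{4. New perturbation.} From the identity $h\circ\Phi=h-\int_0^1Q\circ\Psi_u\,du$ we get
\[ P^+=R+(P\circ\Phi-P)-\int_0^1(Q\circ\Psi_u-Q)\,du, \]
an expression in which $h$ does not occur. On $W$ the gradients of $P$ and $Q$ are at most $Ct^{-1}(\varepsilon+\sup|R|)$, and the flow has speed at most $C\eta t$. The bound on $P^+$ follows.
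\end{proof}

\subsection{Iterations and convergence}\label{s43}

We now prove Proposition~\ref{core} for holomorphic $P$. Let $\lambda=2\cdot4^{\tau(n+m+3)}$, and define
\[ \sigma_j=2^{-j-3}s,\quad s_j=s/2+4\sigma_j,\quad K_j=4^jK_0,\quad t_j=K_j^{-\tau}/8,\quad \varepsilon_j=\lambda^{-j}\varepsilon. \]
Then $s_0=s$, $s_{j+1}=s_j-2\sigma_j$ and $t_{j+1}\leq t_j/4$. Since $K_j\sigma_j=2^{j-3}K_0s$, we can fix $K_0=K_0(n,m,s)$ so that, for all $j$ and with the constant $C$ of Proposition~\ref{step},
\begin{equation}\label{K0}
t_j\leq\sigma_j,\qquad C\sigma_j^{-n}e^{-\pi K_j\sigma_j}\leq(3\lambda)^{-1}.
\end{equation}
From now on, $u\lesssim v$ means $u\leq Cv$ with $C=C(n,m,s)$. By the choice of $\lambda$,
\begin{equation}\label{decay}
\varepsilon_jt_j^{-l}\lesssim2^{-j}\varepsilon,\qquad 0\leq l\leq n+m+3.
\end{equation}

We construct smooth functions $G_0,G_1,\dots$ on $\R^n$. They determine $G^j=G_0+\dots+G_{j-1}$ and, starting from $X^{-1}=X$, the sets
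\[ X^j=\big\{I\in X^{j-1}:\ |k\cdot\nabla(h+G^j)(I)|\geq\tfrac12b_k|k|^{-\tau}\ \text{ for }0<|k|\leq K_j\big\},\qquad W_j=X^j_{t_j}\times\T^n_{s_j}. \]
We claim that, if $\varepsilon_*$ is small, there are holomorphic symplectic embeddings $\Phi^j:W_j\to W_0$ such that, on $W_j$,
\begin{equation}\label{ind}
(h+P)\circ\Phi^j=h_j+P_j,\qquad |P_j|\leq\varepsilon_j,\qquad |D\Phi^j|\leq2,\qquad |\nabla^2(h_j-h)|\leq1.
\end{equation}
Here $h_j$ is holomorphic on $X^j_{t_j}$ and equals $h+G^j$ at its real points. For $j=0$ take $\Phi^0=\Id$.

Assume \eqref{ind} at step $j$. By \eqref{weights}, the gradient of $k\cdot\nabla h_j$ is bounded by $b_k+|k|\leq2b_k$ on $X^j_{t_j}$. So on this set, for $0<|k|\leq K_j$,
\[ |k\cdot\nabla h_j|\geq b_k\big(\tfrac12K_j^{-\tau}-2t_j\big)=2b_kt_j\geq t_j. \]
This is where the weights are used: the same factor $b_k$ controls the size of the divisor and its variation.

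By \eqref{decay}, Proposition~\ref{step} applies with $\eta\lesssim2^{-j}\varepsilon$. It gives a map $\Phi_j$, and we set
\[ \Phi^{j+1}=\Phi^j\circ\Phi_j,\qquad h_{j+1}=h_j+[P_j],\qquad P_{j+1}=P_j^+. \]
By \eqref{K0}, and for small $\varepsilon_*$, we have
\begin{equation}\label{room}
|P_j^+|\leq\tfrac23\varepsilon_{j+1}.
\end{equation}
By convolution, choose a smooth function $\zeta_j$ on $\R^n$, equal to one on $X^j_{t_j/4}\cap\R^n$ and supported in $X^j_{t_j/2}$, with $\|\zeta_j\|_{C^l}\lesssim t_j^{-l}$ for $l\leq m+1$. Put $G_j=\zeta_j[P_j]$. Then $h_{j+1}=h+G^{j+1}$ at the real points of $X^{j+1}_{t_{j+1}}$, and Cauchy's estimates give
\begin{equation}\label{Gj}
\|G_j\|_{C^l}\lesssim\varepsilon_jt_j^{-l},\qquad l\leq m+1.
\end{equation}
For every $i\leq j$, both $|D\Phi_i-\Id|$ and $|\nabla^2[P_i]|$ are $\lesssim2^{-i}\varepsilon$ on $W_{i+1}$. Taking the product and the sum over $i$ gives the last two bounds of \eqref{ind} at step $j+1$, for small $\varepsilon_*$. This proves the claim.

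By \eqref{decay} and \eqref{Gj}, the function $G=\sum_jG_j$ satisfies $\|G\|_{C^{m+1}}\lesssim\varepsilon$ and $|\nabla(G-G^j)|\lesssim\varepsilon t_j$. Hence, for small $\varepsilon_*$ and $0<|k|\leq K_j$,
\[ |k\cdot\nabla(G-G^j)|\leq b_kt_j\leq\tfrac12b_k|k|^{-\tau}. \]
It follows that $Y\subset X^j$ for every $j$.

For $z\in W_{j+1}$, the segment from $z$ to $\Phi_j(z)$ lies in $W_j$. Therefore
\begin{equation}\label{cauchy}
|\Phi^{j+1}-\Phi^j|\leq2|\Phi_j-\Id|\lesssim2^{-j}\varepsilon t_j\qquad\text{on }W_{j+1}.
\end{equation}
So $\Phi^j$ converges uniformly on $Y\times\T^n_{s/2}$ to a map $\Phi$, holomorphic in $\theta$. Since $t_j\leq s_{j+1}$, Cauchy's estimate and \eqref{cauchy} show that $\Phi^j(I,\cdot)$ converges in $C^1(\T^n)$, and that the limit is $O(\varepsilon)$-close to $\theta\mapsto(I,\theta)$. It is thus an embedding, and it is Lagrangian as a $C^1$ limit of Lagrangian embeddings.

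Let $V_F$ denote the Hamiltonian vector field of $F$. As $\Phi^j$ is symplectic, on $Y\times\T^n$ we have
\begin{equation}\label{conj}
V_{h+P}\circ\Phi^j=\partial_\theta\Phi^j\,\nabla(h+G^j)+D\Phi^j\,V_{P_j}.
\end{equation}
The last term is $O(\varepsilon_j/t_j)$ and tends to zero. In the limit, $V_{h+P}\circ\Phi=\partial_\theta\Phi\,\nabla(h+G)$, which proves (a).

Finally, $Y$ is compact, and $\Phi^j$ is injective and preserves volume at real points. Every open neighborhood of the compact set $\Phi(Y\times\T^n)$ contains $\Phi^j(Y\times\T^n)$ for large $j$, and so has measure at least $\Leb Y$. This proves (b).

\subsection{Finitely differentiable perturbations}\label{s44}

We follow Moser's method of analytic approximation. Take $\sigma_j=2^{-j-4}$ and $s_j=4\sigma_j$, so that again $s_{j+1}=s_j-2\sigma_j$, and define $\lambda,K_j,t_j$ as before. Choose $\ell\geq3$ with $2^\ell\geq\lambda$, and let $P^{(j)}$ and $C_\ell$ be given by Lemma~\ref{smooth}. Put $\varepsilon_j=3C_\ell\lambda^{1-j}\varepsilon$; then \eqref{decay} still holds.

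We run the same induction with $P^{(j)}$ in place of $P$ in \eqref{ind}. The only change is that now
\[ P_{j+1}=P_j^++(P^{(j+1)}-P^{(j)})\circ\Phi^{j+1}. \]
The map $\Phi^{j+1}$ is real at real points and its derivative is bounded by $2$. On $W_{j+1}$ its imaginary part is therefore at most $2(t_{j+1}+s_{j+1})\leq10\sigma_{j+1}<2^{-j-1}$. So the new term is defined, and it is bounded by $C_\ell2^{-\ell j}\varepsilon\leq\varepsilon_{j+1}/3$. By \eqref{room}, the induction closes.

The argument for convergence in $C^1(\T^n)$ only used \eqref{cauchy} and $t_j\leq s_{j+1}$. Since $P^{(j)}\to P$ in $C^2$, we may also pass to the limit in \eqref{conj}, with $P^{(j)}$ on the left. The proof of (b) is unchanged. This completes the proof of Proposition~\ref{core}.\qed

\section{Proof of Theorems~\ref{thmT} and~\ref{thmS}}

\subsection{Approximation by polynomials}

\begin{proof}[Proof of Theorem~\ref{thmT}]
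Fix an integer $p\geq4(1+\delta)/\delta$, so that $\rho^p\leq\kappa^{1+\delta}$. Take $r=s=1$. By Lemma~\ref{type}, the polynomials of degree at most $p$ have a common type $(m,M)$. Let $\ell=\max\{\ell(n,m),p+1\}$.

Let $I_0\in X$ with $|I_0|\leq1-\rho$, and set $I=I_0+\rho J$, $J\in\bar D$. This substitution only rescales time. Let $T$ be the Taylor polynomial of degree $p$ of $J\mapsto h(I_0+\rho J)$ at the origin. The Hamiltonian becomes $T+\tilde P$, where
\[ \|\tilde P\|_{C^\ell}\leq C\rho^{p+1}+\kappa^{1+\delta}\leq C\kappa^{1+\delta}. \]
By Cauchy's estimate, for $|e|=1$,
\[ a_T(e)\geq|\nabla^2T(0)e|\geq\rho^2\kappa=\kappa^{1+\delta/2}. \]
By Theorem~\ref{thmU}(i), the part of $\{|I-I_0|<\rho\}\times\T^n$ outside $\cK_\rho(h+P)$ has measure at most $C\rho^n\kappa^\beta$, where $\beta=\delta/(2m(m+1))$. The set $X\cap\{|I|\leq1-\rho\}$ is covered by $O(\rho^{-n})$ such balls. The rest of $X$ has measure $O(\rho)$, and $\rho\leq\kappa^\beta$.
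\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmS}(i)]
Let $f^*\in\cA$ be a trigonometric polynomial in $\theta$, and $g=[f^*]$. For each $I$, the quadratic form $\nabla^2g(I)+2\nu\,\Id$ is non-degenerate on $\ker\nabla^2h(I)$ for all but finitely many $\nu$. For such $\nu$, the symmetric matrices $S=\nabla^2h(I)$ and $B=\nabla^2g(I)+2\nu\,\Id$ satisfy the hypothesis of Lemma~\ref{pencil}. By Fubini's theorem, after adding $\nu|I|^2$ to $f^*$ with $\nu$ arbitrarily small, we may assume that for almost every $I\in D$ there is $c>0$ with
\begin{equation}\label{twist}
|\nabla^2(h+\epsilon g)(I)e|\geq c\epsilon|e|,\qquad e\in\R^n,\quad 0<\epsilon\leq c.
\end{equation}
Such functions $f^*$ are dense in $\cA$. Fix one, and let $\eta>0$.

There is a compact set $X\subset D$, with $\Leb(D\setminus X)<\eta$, on which \eqref{twist} holds with a single $c$ and on which $k\cdot\nabla h\neq0$ for the finitely many non-zero modes $k$ of $f^*$. Choose $\chi\in C^\infty_c(D\times\T^n)$ with $\{h,\chi\}=g-f^*$ near $X\times\T^n$, and let $\Psi_\epsilon$ be its flow. If $|f-f^*|_{r,s}<\epsilon$, then on a fixed neighborhood of $X\times\T^n$,
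\[ (h+\epsilon f)\circ\Psi_\epsilon=h+\epsilon g+P,\qquad\|P\|_{C^\ell}=O(\epsilon^2). \]
Multiply $P$ by a fixed cut-off equal to one near $X$, and apply Theorem~\ref{thmT} with $\delta=1/2$ and $\kappa=c\epsilon$. The slopes of the tori tend to zero with $\epsilon$, so those which meet $X\times\T^n$ lie where the cut-off equals one. Their images under $\Psi_\epsilon$ are KAM tori of $h+\epsilon f$ of slope at most one. Hence $\cL_1(h+\epsilon f)<2\eta$ for all small $\epsilon$ and all $f$ within $\epsilon$ of $f^*$.

Consequently, the set of $f$ such that $\cL_1(h+\epsilon f)<2\eta$ for some $0<\epsilon<\eta$ has dense interior. Intersecting over $\eta=1/j$, $j\geq1$, gives the result.
\end{proof}

\subsection{A smooth counterexample}

\begin{proof}[Proof of Theorem~\ref{thmS}(ii)]
\textit{1. The Hamiltonian.} Let $F\subset[-1,1]$ be a Cantor set containing $\pm1$, such that $\Leb\{I\in D:I_1\notin F\}<\eta$. Let $\psi\geq0$ be a smooth function, supported in $[-1,1]$, which vanishes on $F$ and is positive and analytic in each gap of $F$. We take
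\[ h(I)=\omega\cdot I+\psi(I_1),\qquad\omega=(\alpha,1), \]
with $\alpha\in(0,1)$ irrational. The function $\psi'$ vanishes on $F$ and is analytic and non-constant in each gap. So $\alpha+\psi'(I_1)$ is rational for only countably many $I_1$, and $h$ is non-resonant.

The number $\alpha$ will be the limit of irreducible fractions $p_j/q_j\in(0,1)$, with $q_j\to\infty$. Given $p_j/q_j$, put
\[ v_j=(p_j/q_j,1),\qquad k_j=(q_j,-p_j),\qquad A_j=e^{-q_j^2},\qquad\delta_j=A_j/j^2. \]
Almost every point of $F$ is a limit of gaps from both sides, and every gap contains a critical point of $\psi$. Hence there are $w_j>0$ and $F_j\subset F$, with $\Leb(F\setminus F_j)\leq1/j$, such that each $x\in F_j$ has on each side, within distance $\delta_j$, a critical point where $\psi\geq w_j$.

Next we choose $0<\epsilon_j<1/j$ small, as required in step 3, in terms of $j,q_j,w_j$ only. The later fractions are then taken so close to $p_j/q_j$ that $\alpha$ is irrational and
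\[ |\omega-v_j|\leq\epsilon_j^2. \]
As in \cite{BF14}, consider the periodic average $[f]_{v_j}(I,\theta)=\int_0^1f(I,\theta+tq_jv_j)\,dt$. It retains exactly the modes that are multiples of $k_j$. Let $\mathcal O_j$ be the open set of $f\in\cA$ such that
\[ |f|_{r,s}<j,\qquad\sup_{\bar D\times\T^2}\big|[f]_{v_j}-[f]-A_j\cos(2\pi k_j\cdot\theta)\big|<A_j/j. \]
If $f^*$ is a trigonometric polynomial in $\theta$, then $f^*+A_j\cos(2\pi k_j\cdot\theta)$ belongs to $\mathcal O_j$ for large $j$ and tends to $f^*$. So the functions belonging to infinitely many $\mathcal O_j$ form a residual set.

\medskip

\textit{2. An identity on invariant graphs.} Let $f\in\mathcal O_j$, and write $v,q,\epsilon$ for $v_j,q_j,\epsilon_j$. The constants in $O(\cdot)$ may depend on $j$ and $q$, but not on $\epsilon$, $\alpha$ or $f$. Constants denoted $C$ are in addition independent of $j$ and $q$.

Consider a KAM torus $\{I=U(\theta)\}$ of $H=h+\epsilon f$, of slope at most one. On it $H$ is a constant $E$. The form $U\cdot d\theta$ is closed; let $q\gamma$ be its integral over the homology class $qv\in\Z^2$. We claim that at every point $(I^0,\theta^0)$ of the torus where $\psi'(I^0_1)=0$,
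\begin{equation}\label{ident}
E-\gamma=\psi(I_1^0)+\epsilon[f]_v(I^0,\theta^0)+O(\epsilon^2).
\end{equation}
Indeed, for $0\leq t\leq q$ the orbit of this point satisfies $I(t)=I^0+O(\epsilon)$ and $\dot\theta(t)=v+O(\epsilon)$. Close the path $\theta(t)$ into a loop of class $qv$ by a segment of length $O(\epsilon)$. On that segment $U-I^0=O(\epsilon)$, because the slope is at most one. Integrating $(U-I^0)\cdot d\theta$ over the loop gives
\[ \gamma=\frac1q\int_0^qv\cdot I(t)\,dt+O(\epsilon^2). \]
On the other hand, since $\psi'(I_1^0)=0$,
\[ E=v\cdot I(t)+\psi(I^0_1)+\epsilon f(I^0,\theta^0+tv)+O(\epsilon^2). \]
Averaging over $t\in[0,q]$ yields \eqref{ident}.

\medskip

\textit{3. Few points lie on tori.} Suppose that the torus contains a point $(I^0,\theta^0)$ with $I^0_1\in F_j$. Then \eqref{ident} reads
\begin{equation}\label{base}
E-\gamma=\epsilon[f]_v(I^0,\theta^0)+O(\epsilon^2).
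\end{equation}
By \eqref{ident} again, $\psi=O(\epsilon)$ at every point of the torus where $\psi'=0$. For small $\epsilon_j$, the function $U_1$ therefore omits the critical points where $\psi\geq w_j$. As the torus is connected, $|U_1-I^0_1|\leq\delta_j$ everywhere. The equation $H=E$ then gives $|U-I^0|\leq C\delta_j$, provided $j\epsilon_j\leq\delta_j$.

Now average the equation $H(U(\theta),\theta)=E$ over the closed line $\theta=tv$, $0\leq t\leq q$. The average of $v\cdot U$ is $\gamma$, and $\psi\geq0$, so
\[ E-\gamma\geq\epsilon[f]_v(I^0,0)-Cj\delta_j\epsilon-O(\epsilon^2). \]
Comparing with \eqref{base}, we get $[f]_v(I^0,\theta^0)\geq[f]_v(I^0,0)-CA_j/j$ if $\epsilon_j$ is small enough. Since $f\in\mathcal O_j$, this forces
\[ \cos(2\pi k_j\cdot\theta^0)\geq1-C/j. \]
The set of such $\theta^0$ has measure at most $Cj^{-1/2}$. Therefore
\[ \Leb\cK_1(h+\epsilon_jf)\leq\eta+2/j+Cj^{-1/2},\qquad f\in\mathcal O_j, \]
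and the result follows for every $f$ belonging to infinitely many $\mathcal O_j$.
\end{proof}

\appendix

\section{Technical lemmas}

\begin{lemma}\label{type}
The elements of a finite-dimensional space of analytic integrable Hamiltonians have a common type $(m,M)$.
\end{lemma}

\begin{proof}
Their first partial derivatives span a finite-dimensional space $W$. For $I\in\bar D$, let $J^m_I$ send $\phi\in W$ to its $m$-jet at $I$. The kernels of the maps $J^m_I$ decrease with $m$, and by analyticity their intersection is trivial. So $J^m_I$ is injective for some $m$, and it remains injective at nearby points. By compactness, a single $m\geq1$ works on $\bar D$. Then $|J_I^m\phi|$ has a positive minimum over $I\in\bar D$ and $\sup_{D_r}|\phi|=1$.
\end{proof}

\begin{lemma}\label{pencil}
Let $S,B$ be linear maps from $\R^n$ to a normed space. Assume that $e\in\ker S$ and $Be\in S(\R^n)$ imply $e=0$. Then there is $c>0$ such that $\|(S+\epsilon B)e\|\geq c\epsilon|e|$ for all $e$ and all $0<\epsilon\leq c$.
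\end{lemma}

\begin{proof}
Otherwise there are unit vectors $e_j$ and numbers $\epsilon_j\to0$ with $(S+\epsilon_jB)e_j=o(\epsilon_j)$. We may assume that $e_j\to e$. Then $Se=0$, and $Be=-\lim\epsilon_j^{-1}Se_j$ belongs to the closed subspace $S(\R^n)$. This contradicts $|e|=1$.
\end{proof}

The next lemma is a form of Pyartli's estimate \cite{Pya69}; see also \cite{Rus01}.

\begin{lemma}\label{sub}
There are $c,C>0$, depending only on $n,r,m,M$, with the following property. Let $\phi_0$ be holomorphic on $D_r$, with $|\phi_0|\leq1$ there and $\max_{|\alpha|\leq m}|\partial^\alpha\phi_0|\geq1/M$ on $D$. Let $\|\phi_1\|_{C^m(\R^n)}\leq c$. Then for all $\gamma>0$,
\[ \Leb\{I\in D:|\phi_0(I)+\phi_1(I)|<\gamma\}\leq C\gamma^{1/m}. \]
\end{lemma}

\begin{proof}
By equivalence of norms on homogeneous polynomials, there is $c_0>0$ such that at each $I\in D$ we have $|\partial_w^l\phi_0(I)|\geq3c_0$ for some $l\leq m$ and some unit vector $w$. By Cauchy's estimate, and for small $c$, the function $\phi=\phi_0+\phi_1$ satisfies $|\partial^l_w\phi|\geq c_0$ on a ball of uniform radius around $I$. A bounded number of these balls cover $D$. We may assume that $\gamma\leq c_0$, so the balls with $l=0$ do not contribute.

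If $l\geq1$, restrict $\phi$ to a chord of the ball parallel to $w$, and suppose that $\{|\phi|<\gamma\}$ has length $L>0$ on this chord. It then contains $l+1$ points at mutual distances at least $L/(2l+2)$. The divided difference of $\phi$ at these points has modulus at least $c_0/l!$ and at most $(l+1)\gamma((2l+2)/L)^l$. Thus $L\leq C\gamma^{1/l}\leq C\gamma^{1/m}$, and Fubini's theorem concludes the proof.
\end{proof}

We finally recall the smoothing lemma of Jackson, Moser and Zehnder; see \cite{Sal04}.

\begin{lemma}\label{smooth}
For each integer $\ell\geq3$ there is $C_\ell=C(n,\ell)$ with the following property. Let $P\in C^\ell(\R^n\times\T^n)$ with $\|P\|_{C^\ell}\leq\varepsilon$. Then there are functions $P^{(j)}$, $j\geq0$, holomorphic on $S_j=\{|\operatorname{Im}(I,\theta)|<2^{-j}\}$ and real at real points, such that
\[ \sup_{S_0}|P^{(0)}|\leq C_\ell\varepsilon,\qquad\sup_{S_{j+1}}|P^{(j+1)}-P^{(j)}|\leq C_\ell2^{-\ell j}\varepsilon, \]
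and $P^{(j)}\to P$ in $C^2(\R^n\times\T^n)$.
\end{lemma}

\end{document}
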